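\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Counting Quadratic Fields with an Elliptic Curve\\ of Everywhere Good Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of real, or of imaginary, quadratic fields of absolute discriminant at most $X$ over which some elliptic curve has everywhere good reduction is asymptotic to a positive constant times $X/\sqrt{\log X}$. Such a formula was known only under the $abc$ conjecture, and only for curves with rational $j$-invariant. We also show that for any finite set $S$ of primes, over all but $O(X^{1-\delta})$ quadratic fields, every elliptic curve with good reduction outside $S$ has rational $j$-invariant. The proof combines the outer automorphism of $S_6$ with a uniformity estimate for unit equations in composita of number fields.
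\end{abstract}

\section{Introduction}
By a theorem of Tate, every elliptic curve over $\Q$ has a prime of bad reduction \cite{Ogg}. This fails over some quadratic fields, such as $\Q(\sqrt6)$ and $\Q(\sqrt{29})$, and one would like to know how often it fails. Let $N^+(X)$, respectively $N^-(X)$, be the number of real, respectively imaginary, quadratic fields of absolute discriminant at most $X$ over which there is an elliptic curve with everywhere good reduction.

Setzer \cite{Set78} and Stroeker \cite{Str} showed that there is no such curve over an imaginary quadratic field of class number prime to $6$. Many individual fields have been settled by computation, see e.g.\ \cite{CL}. Setzer \cite{Set81} described the curves with rational $j$-invariant, and Clemm and Trebat-Leder \cite{CT} deduced from his description that
\begin{equation}\label{lower}
N^\pm(X)\gg X/\sqrt{\log X}.
\end{equation}
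Assuming the $abc$ conjecture, Matschke and Mudigonda \cite{MM} proved an asymptotic formula of this order for the fields that carry such a curve with $j\in\Q$. As far as we know, even the bound $N^\pm(X)=o(X)$ has been open.

Our main result is an unconditional asymptotic formula, with no restriction on $j$.

\begin{theorem}\label{main}
There are constants $C^+,C^->0$ such that
$$N^\pm(X)\sim C^\pm\frac{X}{\sqrt{\log X}}.$$
The same formula holds if only curves with rational $j$-invariant are allowed.
\end{theorem}

\begin{corollary}
Over $100\%$ of quadratic fields, ordered by discriminant, every elliptic curve has a prime of bad reduction.
\end{corollary}

The irrational $j$-invariants are controlled by the next theorem, in which bad reduction is allowed at a fixed set of primes.

\begin{theorem}\label{irr}
Let $S$ be a finite set of places of $\Q$. There is $\delta>0$ such that, for all but $O(X^{1-\delta})$ quadratic fields $K$ with $\Disc(K)\le X$, every elliptic curve over $K$ with good reduction outside $S$ has rational $j$-invariant.
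\end{theorem}

Call an algebraic number $u$ \emph{$S$-exceptional} if $u$ and $1-u$ are units at all finite places not above $S$. Both theorems rest on the following estimate. It is important that it is uniform in $M$ and that the height of $u$ is unrestricted.

\begin{theorem}\label{unit}
Let $k$ be $\Q$ or a quadratic field, and let $m\in\{2,3\}$. Let $X\ge2$, and let $M\supseteq k$ be Galois over $\Q$ with $[M:\Q]\le6$ and $\Disc(M)\le X^4$. Then there are $O(X^{1-\delta})$ extensions $L/k$ of degree $m$ with $\Disc(L)\le X$ for which the compositum $M\tilde L$ contains an $S$-exceptional number outside $M$. Here $\delta>0$ and the implied constant depend only on $k$ and $S$.
\end{theorem}

The closest results on unit equations that we know are those of Freitas and Siksek \cite{FS} on quadratic fields with $S=\{2,\infty\}$, and of Khawaja and Siksek \cite{KS1,KS2}, who prove in particular that $100\%$ of cubic fields contain no exceptional unit.

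We prove Theorem \ref{unit} by constructing one auxiliary polynomial that serves many neighbouring fields at once. The construction is in the tradition of Thue and Siegel and of the $G$-function method \cite{Bom}. The division of the parameters into short progressions is familiar from the determinant method \cite{BP,HB}. The argument needs a family of fields that nearly fills a box of integer parameters, and the fields $K(E[2])$ do not obviously form such a family. We get around this by passing to the twin sextic algebra, in the sense of \cite{Rob}. The twin turns out to be a cubic extension of one of finitely many fixed quadratic algebras.

In section 2, we compute the discriminant of the twin algebra and describe the fields that belong to a given rational $j$-invariant. In section 3, we prove an approximation lemma. In section 4, we use it to prove Theorem \ref{unit}. Theorems \ref{irr} and \ref{main} are proved in section 5.\\

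\noindent\textbf{Notations}\\
$S$: a finite set of places of $\Q$, which we always take to contain $\infty$\\
$\Z_S$: the ring of $S$-integers of $\Q$\\
$\Disc(B)$: the absolute value of the discriminant of an \'etale $\Q$-algebra $B$\\
$\Disc^S(B)$: the part of $\Disc(B)$ prime to $S$\\
$\tilde B$: the Galois closure, or splitting field, of $B$ over $\Q$\\
$|\cdot|_w$: the absolute value at $w$ that extends the standard one on $\Q_v$, where $w\mid v$\\
$n_w$: the local degree at $w$ over $\Q_v$\\
$h(u)$: the absolute logarithmic Weil height

\section{Discriminant of the Two-Division Field}
\subsection{The Twin Algebra}

\begin{theorem}\label{twin}
Suppose $2\in S$. Let $K$ be a quadratic field, and let $E/K$ have good reduction outside $S$. Then there are a quadratic \'etale $\Q$-algebra $k$, unramified outside $S$, and a cubic \'etale $k$-algebra $B$ such that
$$\Disc^S(B)=\Disc^S(K),$$
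and $\tilde B$ contains an $S$-exceptional number $\lambda$ with $j(E)\in\Q(\lambda)$.
\end{theorem}
\begin{proof}
Write $E$ as $y^2=g(x)$, and regard $B_0=K[x]/(g)$ as a sextic algebra over $\Q$. Its six homomorphisms to $\bar\Q$ form two triples, one for each embedding of $K$. This embeds $G=\Gal(\tilde B_0/\Q)$ in $S_3\wr C_2$.

Let $\Omega$ be the set of six matchings between the two triples. Choosing one matching identifies $\Omega$ with $S_3$. An element of $G$ then acts by $\sigma\mapsto a\sigma b$ if it preserves the triples, and by $\sigma\mapsto a\sigma^{-1}b$ if it exchanges them. This action is faithful, because $S_3$ has trivial centre and inversion is not an automorphism of $S_3$. It also preserves the partition of $\Omega$ into even and odd permutations. Let $B$ be the \'etale algebra of $\Omega$, and let $k$ be that of the set of two blocks. Then $\tilde B=\tilde B_0$.

The extension $\tilde B_0/K$ is unramified outside $S$. So for $p\notin S$ the inertia group in $G$ is trivial unless $p$ ramifies in $K$. In that case it is generated by an involution exchanging the triples. Such an involution is itself a matching, and if we use it to identify $\Omega$ with $S_3$, it acts by $\sigma\mapsto\sigma^{-1}$. This is a single transposition of $\Omega$, and it preserves both blocks. Hence $p$ is unramified in $k$ and, being odd, divides $\Disc(B)$ exactly once.

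Finally, $\tilde B$ contains the Legendre parameter $\lambda$ of $E$, which is a root of
$$256(Y^2-Y+1)^3-j(E)Y^2(Y-1)^2.$$
This polynomial is integral outside $S$. Its leading coefficient and its values at $0$ and $1$ all equal $256$. So $\lambda$ is $S$-exceptional.
\end{proof}

\subsection{Rational $j$-invariants}
For $j\in\Q$, let $\cF_j$ be the set of quadratic fields over which a curve with invariant $j$ has everywhere good reduction. Call $j$ \emph{admissible} if $\cF_j$ is not empty. An admissible $j$ is an integer, and Setzer \cite{Set81} proved that $0$ and $1728$ are not admissible. He also described $\cF_j$ by explicit congruences. We need only the shape of his description, and we derive it here.

Let $j$ be admissible, and let $E_0/\Q$ have invariant $j$. Every curve with invariant $j$ over a quadratic field $K$ is a quadratic twist of $E_0$ over $K$. For $\ell\ne p$, the inertia group $I_p$ acts on the Tate module $T_\ell E_0$ through a finite group $\Phi_p\subset \mathrm{SL}_2(\Z_\ell)$, with kernel independent of $\ell$ \cite{ST}.

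If $K\in\cF_j$ and $w\mid p$, then $I_w$ acts through $\pm1$ and has index at most $2$ in $I_p$. Since $-1$ is the only involution in $\mathrm{SL}_2(\Z_\ell)$, the group $\Phi_p$ is cyclic of order $1$, $2$ or $4$. Put
$$c=c(j)=\prod_{|\Phi_p|=4}p.$$
For $p\nmid c$, inertia acts through the restriction of a real Dirichlet character of $p$-power conductor. After twisting, we may therefore assume that $E_0$ has good reduction outside $c$. Tate's theorem now gives $c>1$. Shafarevich's theorem shows that each value of $c$ comes from finitely many $j$.

A prime $p\mid c$ ramifies in every $K\in\cF_j$, and $I_p\to\Phi_p/\{\pm1\}$ is the restriction of the character of $K_w/\Q_p$. It corresponds to a nontrivial quadratic character $\psi_p$ of $\Z_p^\times$ that depends only on $j$. Thus
$$\psi_j=\prod_{p\mid c}\psi_p$$
is a nontrivial primitive quadratic Dirichlet character of conductor at most $4c$. For a given $c$ there are at most three possibilities for $\psi_j$.

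\begin{lemma}\label{setzer}
Let $j$ be admissible. A quadratic field $K$ lies in $\cF_j$ if and only if
\begin{enumerate}
\item the completions of $K$ at the primes dividing $c$ satisfy a certain condition, which depends only on $j$ and forces these primes to ramify; and
\item $\psi_j(q)=1$ for every prime $q\nmid c$ that ramifies in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
We include in (1) the necessary condition that each $p\mid c$ ramifies in $K$ and that $I_w$ acts through $\pm1$ for $w\mid p$. Extend this character of $I_w$ to a quadratic character $\chi_w$ of $K_w^\times$. Then $K\in\cF_j$ exactly when some character of $\mathbb A_K^\times/K^\times\mathbb A_K^{\times2}$ agrees with $\chi_w$ on $O_w^\times$ for $w\mid c$, and is unramified at the other finite places.

This prescribes the character on the open subgroup of totally positive unit id\`eles. It extends if and only if it is trivial on the intersection of that subgroup with $K^\times\mathbb A_K^{\times2}$. In other words, we need
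$$\prod_{w\mid c}\chi_w(\alpha)=1$$
for every totally positive $\alpha\in K^\times$ all of whose valuations are even.

Such an $\alpha$ has norm $b^2$ with $b\in\Q$, and we may choose the sign of $b$ so that $\alpha+b\ne0$. The identity $\alpha(\Tr\alpha+2b)=(\alpha+b)^2$ shows that $\alpha$ is a squarefree integer $a$ times a square. We have $a>0$ if $K$ is real. If $K$ is imaginary, we can arrange $a>0$ by multiplying by the discriminant. The positive squarefree $a$ that occur are exactly the products of ramified primes. So the condition is that $\prod_{w\mid c}\chi_w(q)=1$ for every ramified prime $q$.

For $q\mid c$ we add this condition to (1). It remains to show that $\chi_w=\psi_p$ on $\Z_p^\times$. Over the unramified quadratic extension $U$ of $\Q_p$, the character $I_p\to\Phi_p\simeq\mu_4$ extends to a character $\xi$ of $U^\times$. It agrees with $\chi_w$ on $I_w$, and its square agrees with $\psi_p$ on $I_p$. Write $a\in\Z_p^\times$ as the norm of a unit $b$ of $U$. Norm functoriality in local class field theory gives
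$$\chi_w(a)=\chi_w(\Nm_{UK_w/K_w}b)=\xi(\Nm_{UK_w/U}b)=\xi(b)^2=\psi_p(a).\qedhere$$
\end{proof}

\begin{lemma}\label{cj}
Let $j$ be admissible with $c(j)\ne2$, and let $S=\{2,\infty\}$. Then there is a field $L$ of degree $2$ or $3$ such that $\Disc^S(L)$ is the odd part of $c(j)$ and $\tilde L$ contains an irrational $S$-exceptional number.
\end{lemma}
\begin{proof}
An element of order $4$ in $\mathrm{SL}_2(\Z_2)$ has trace $0$, while an element congruent to $1$ modulo $2$ has trace $2$ modulo $4$. So inertia at an odd $p\mid c$ acts on $E_0[2]\setminus\{0\}$ as a transposition. At the other odd primes it acts trivially. The cubic algebra of $E_0[2]\setminus\{0\}$ is therefore $L$ or $\Q\times L$, for a field $L$ with the stated discriminant.

As in Theorem \ref{twin}, the Legendre parameter lies in $\tilde L$ and is $S$-exceptional. Its six values are distinct because $j\ne0,1728$. Hence it is moved by every nontrivial element of $\Gal(\tilde L/\Q)$.
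\end{proof}

\section{Approximation Lemma}
Suppose we are given an invertible matrix of power series at each place of $S$. We look for a vector of polynomials whose images under these matrices are all small on an interval. The next lemma says that one can do almost as well as Minkowski's theorem does at a single point, provided the series converge far beyond the interval.

\begin{lemma}\label{siegel}
Let $N,R$ and $J\le I$ be positive integers. Let $Q\ge1$, $W=4N^2Q^2$ and $\rho\ge4R$, and suppose $\rho^J\ge W$. For $v\in S$, let $A_v\in\mathrm{GL}_N(\Q_v[[x]])$. Suppose that in every entry of $A_v$ and of $A_v^{-1}$, the coefficient of $x^i$ has absolute value at most $Q\rho^{-i}$. Put $V_v=1$ for finite $v$, and
$$V_\infty=2(3W)^{|S|J/I}\prod_{v\in S}|\det A_v(0)|_v^{1/N}.$$
Then there is a nonzero $f\in\Z_S[x]^N$ of degree less than $I$ such that, for every $v\in S$:
\begin{enumerate}
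\item the coefficients of $f$ have $v$-adic absolute value at most $2NQV_v$;
\item at each integer $0\le\tau\le R$, all Taylor coefficients of $A_vf$ have absolute value at most $1$ if $v$ is finite, and at most $3V_\infty(2R)^{2I}$ if $v=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A_vf=\sum_i y_{v,i}x^i$, and let $\|\cdot\|$ be the maximum norm. Consider the conditions
\begin{equation}\label{head}
\|y_{v,i}\|\le V_v\qquad(v\in S,\ 0\le i<I).
\end{equation}
Multiplying by $A_v^{-1}$ modulo $x^I$ shows that (\ref{head}) implies (1). Multiplying back by $A_v$ then gives
\begin{equation}\label{tail}
\|y_{v,i}\|\le WV_v\rho^{I-i}\qquad(i\ge I).
\end{equation}

The map $f\mapsto(y_{v,i})_{i<I}$ is block triangular with determinant $\det A_v(0)^I$. So the conditions (\ref{head}) at the finite places define a lattice of covolume $\prod_{v\ne\infty}|\det A_v(0)|_v^I$. The conditions at $\infty$, with $V_\infty/2$ in place of $V_\infty$, define a box of volume $V_\infty^{NI}|\det A_\infty(0)|^{-I}$. By Blichfeldt's principle, some translate of the box contains at least $2^{NI}(3W)^{|S|JN}$ lattice points. Subtract one of these points from all of them. The resulting vectors, and their differences, satisfy (\ref{head}).

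By (\ref{tail}), each of the $|S|JN$ coordinates of the $y_{v,i}$ with $I\le i<I+J$ lies in a ball of radius $WV_v$ in $\Q_v$. This ball is covered by at most $3W$ sets of diameter at most $V_v$. By the pigeonhole principle, some nonzero difference $f$ has $\|y_{v,i}\|\le V_v$ for all $i<I+J$. For $i\ge I+J$, (\ref{tail}) gives $\|y_{v,i}\|\le V_v\rho^{I+J-i}$.

This proves (2) at the finite places. At $\infty$ it gives $\|A_\infty f\|\le3V_\infty(2R)^{I+J}$ on the complex disc $|x|\le2R$. Now apply Cauchy's inequality on the circle of radius $1$ about $\tau$.
\end{proof}

\section{Uniformity Estimate for Unit Equations}
We use two known results.

\medskip
\noindent\textbf{Height bound.} If $u$ is an $S$-exceptional element of a number field $K$ of degree $n$, then
\begin{equation}\label{baker}
h(u)\ll_{n,S}\Disc(K).
\end{equation}
This follows from the bound of Bugeaud and Gy\H{o}ry \cite{BG} in terms of the $S$-regulator, together with Landau's bound for the class number times the regulator.

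\medskip
\noindent\textbf{Hilbert irreducibility} \cite{Wal,PS}. Let $\Phi\in\Z[x,Y]$ be irreducible, of total degree $D$ and of positive degree in $Y$, with coefficients bounded by $\|\Phi\|$. Then for $R\ge1$ the polynomial $\Phi(\tau,Y)$ is irreducible of degree $\deg_Y\Phi$ for all but
\begin{equation}\label{hit}
O_{D,\epsilon}\big((\|\Phi\|R)^\epsilon R^{1/2}\big)
\end{equation}
integers $0\le\tau\le R$.

\subsection{Uniformity in a short interval}
Throughout this subsection, $\gamma>0$ is fixed and $H$ is large. We call a polynomial with algebraic integer coefficients \emph{moderate} if its degree is $O(1)$ and all conjugates of its coefficients are at most $H^{O(1)}$ in absolute value. By Gelfond's inequality, the factors of a nonzero moderate polynomial over $\Z$ are moderate.

Let $M$ be a number field of degree $O(1)$ with $\Disc(M)\le H^{O(1)}$. Let $F\in O_M[x,Z]$ be moderate and monic in $Z$. Put
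$$\cO=O_M[x,Z]/(F),\qquad \cK=M(x)[Z]/(F),\qquad K_\tau=M[Z]/(F(\tau,Z)),$$
and let $\Delta=\Nm_{M/\Q}\disc_ZF\in\Z[x]$. Write $\theta$ for the image of $Z$, and $n=[\cK:\Q(x)]$.

If $\tau\in\Z$ and $\Delta(\tau)\ne0$, then Hensel's lemma expands each element of $\cO$ as a series in $K_\tau[[x-\tau]]$. Let $\theta_\tau$ be the image of $Z$ in $K_\tau$, and let $\beta=F_Z(\tau,\theta_\tau)$. Then $\beta$ divides $\disc_ZF(\tau,Z)$, and we have Eisenstein's estimate
\begin{equation}\label{eis}
\theta\in O_M[\theta_\tau][[(x-\tau)/\beta^2]].
\end{equation}
Indeed, the substitution $x=\tau+\beta^2y$, $Z=\theta_\tau+\beta z$ turns $\beta^{-2}F$ into $z+yg_1(y,z)+z^2g_2(z)$ with $g_1,g_2$ integral. This can be solved recursively for $z$ as a series in $y$.

We make two assumptions.
\begin{itemize}
\item[(A)] $F$ is irreducible over $M((1/x))$. Thus $\cK$ is a field with only one place above $x=\infty$.
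\item[(B)] $\Delta(0)\ne0$. For each $v\in S$, the coefficients of $x^i$ in $1/\Delta$ and in $\theta\in K_0[[x]]$ have absolute value at most $H^{O(1)-\gamma i}$ under every homomorphism $K_0\to\bar\Q_v$.
\end{itemize}
All constants below depend only on $S$, $\gamma$ and the implied constants in this setup. We say that an algebraic number is \emph{constant} if it is conjugate over $\Q$ to an element of $\cK$.

\begin{theorem}\label{short}
There is $0<\eta<\gamma$ with the following property. Put $R=\lfloor H^\eta\rfloor$. Then for all but $O(R^{3/4})$ integers $0\le\tau\le R$, the algebra $K_\tau$ is a field and all its $S$-exceptional elements are constant.
\end{theorem}

We first identify the completions of the different $K_\tau$. Let $e_1,\dots,e_n$ be the $\Z[x]$-basis of $\cO$ formed from the powers of $\theta$ and an integral basis of $M$ of size $H^{O(1)}$. For $v\in S$, write $K_0\otimes\Q_v=\prod_{w\mid v}K_w$. Give $K_w$ an integral basis if $v$ is finite, and the basis $\{1\}$ or $\{1,\sqrt{-1}\}$ if $v=\infty$. Let $\Theta_v(x)$ be the matrix whose columns are the coordinates of the series $e_i\in K_0[[x]]$.

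The matrix $\Gamma=(\Tr e_ie_{i'})$ has moderate entries and determinant $\pm\Disc(M)^{\deg_ZF}\Delta$. If $\Gamma_v$ is the matrix of the trace form on $K_0\otimes\Q_v$, then
$$\Gamma=\Theta_v^{\mathsf T}\Gamma_v\Theta_v,\qquad\text{so}\qquad\Theta_v^{-1}=\Gamma^{-1}\Theta_v^{\mathsf T}\Gamma_v.$$
Put $\rho=H^{\gamma/2}$. By (B), the coefficients of $x^i$ in $\Theta_v^{\pm1}$ are at most $H^{O(1)}\rho^{-i}$.

For an integer $0\le\tau\le\rho/4$, evaluation at $\tau$ is therefore a ring isomorphism
\begin{equation}\label{iso}
K_\tau\otimes\Q_v\simeq\prod_{w\mid v}K_w,
\end{equation}
with matrix $\Theta_v(\tau)$. By the uniqueness in Hensel's lemma, it carries the formal expansion at $\tau$ of an element of $\cO$ to the Taylor expansion at $\tau$ of the corresponding convergent series. When $K_\tau$ is a field, we use (\ref{iso}) to index its places above $S$ by the $w$.

\begin{lemma}\label{aux}
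There are constants $0<\eta<\gamma/2$ and $c_1,C_1,\nu_0>0$ with the following property. Let $R=\lfloor H^\eta\rfloor$. Let $l\ge1$ be an integer, let $h_0$ exceed a suitable constant, and suppose that
$$\nu:=lh_0/\log H\ge\nu_0.$$
Consider the pairs $(\tau,u)$ such that $0\le\tau\le R$, $K_\tau$ is a field, and $u\in K_\tau$ is $S$-exceptional with $h_0\le h(u)\le1.1h_0$. They can be divided into $O(1)$ classes, so that for each class there is a nonzero polynomial
$$f(x,Y)=\sum_{i=1}^n\sum_{b=0}^l f_{i,b}(x)e_iY^b\in\cO[Y],\qquad f_{i,b}\in\Z[x],$$
with these properties:
\begin{enumerate}
\item the $f_{i,b}$ have degree at most $C_1\nu$ and coefficients at most $H^{C_1\nu}$ in absolute value;
\item for each $(\tau,u)$ in the class, the series $f(x,u)\in K_\tau[[x-\tau]]$ vanishes to order greater than $c_1\nu$.
\end{enumerate}
None of the constants depends on $l$ or $h_0$.
\end{lemma}
\begin{proof}
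For $w$ above $S$, put
$$\lambda_w=\max\big(\log^+|u|_w,\ \log^+|u|_w^{-1},\ \log^+|1-u|_w^{-1}\big).$$
The sum of these three quantities is at most $\lambda_w+O(1)$. Since $u$ is $S$-exceptional, their sums over $w$ with weights $n_w/n$ are $h(u)$, $h(u)$ and $h(1-u)$. Hence $\lambda_w\ll h_0$ and
\begin{equation}\label{three}
\sum_w\frac{n_w}{n}\lambda_w\ge3h_0-O(1).
\end{equation}
Choose a local parameter $y_w\in\{Y,\,Y-1,\,1/Y\}$ with $|y_w(u)|_w=e^{-\lambda_w}$.

Classify the pairs by the parameters $y_w$ and the integers $\lfloor10|S|\lambda_w/h_0\rfloor$. There are $O(1)$ classes; fix one. By (\ref{three}), we can choose $\pi_w\in\Q_v^\times$, depending only on the class, such that
\begin{equation}\label{pi}
|y_w(u)|_w\le|\pi_w|_v\le1,\qquad |\pi_w|_v^{-1}\le e^{O(h_0)},\qquad\prod_w|\pi_w|_v^{n_w/n}\le e^{-2.8h_0}.
\end{equation}

Regard $f$ as a vector of $N=n(l+1)$ polynomials. Write its image in $K_w[[x]][Y]$ as
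\begin{equation}\label{exp}
\sum_{b=0}^l g_{w,b}(x)y_w^b,\qquad\text{or as}\qquad Y^l\sum_{b=0}^l g_{w,b}(x)y_w^b\quad\text{if }y_w=1/Y.
\end{equation}
Let $A_v$ be the matrix that sends $f$ to the coordinates of the series $\pi_w^bg_{w,b}$, for $w\mid v$ and $0\le b\le l$. It is the product of three matrices: a block diagonal matrix with $l+1$ copies of $\Theta_v$, a matrix of determinant $\pm1$ which together with its inverse has integer entries of size at most $2^l$, and a diagonal matrix of powers of the $\pi_w$. So the coefficient bounds of Lemma \ref{siegel} hold with $Q=e^{O(lh_0)}$. By (\ref{pi}),
$$\prod_{v\in S}|\det A_v(0)|_v^{1/N}=\prod_{v\in S}|\det\Theta_v(0)|_v^{1/n}\prod_w|\pi_w|_v^{n_wl/(2n)}\le H^{O(1)}e^{-1.4lh_0}.$$

Take $J=\lceil\log W/\log\rho\rceil$, so that $J\ll\nu$. Take $I=\kappa J$, where the integer $\kappa$ is a constant large enough that $(3W)^{|S|/\kappa}\le e^{lh_0/20}$. Since $I\ll\nu$, we can then choose the constant $\eta$ so small that $(2R)^{2I}\le e^{lh_0/20}$ and $4R\le\rho$. Let $f$ be the vector given by Lemma \ref{siegel}.

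Let $(\tau,u)$ be in the class, and let $z_s\in K_\tau$ be the coefficient of $(x-\tau)^s$ in $f(x,u)$. At a place $w$ not above $S$, (\ref{eis}) gives
$$|z_s|_w\le|\Delta(\tau)|_w^{-2s}.$$
At a place $w$ above $v\in S$, (\ref{pi}) and (\ref{exp}) show that $|z_s|_w$ is at most $\max(1,|u|_w)^l$ times the bound in Lemma \ref{siegel}(2), with an extra factor $2(l+1)$ if $v=\infty$. Multiplying over all places of $K_\tau$, we get
$$\prod_w|z_s|_w^{n_w/n}\le(l+1)H^{O(1)}|\Delta(\tau)|^{2s}e^{(1.1-1.4+0.1)lh_0}\le H^{O(s+1)-\nu/10}.$$
If $\nu_0$ is large and $c_1$ is small, this is less than $1$ for all $s\le c_1\nu$. The product formula then gives $z_s=0$, which proves (2).

Finally, scale $f$ so that the $f_{i,b}$ have coprime integer coefficients. By Lemma \ref{siegel}(1), these coefficients are at most $(2NQ)^{|S|}V_\infty\le H^{O(\nu)}$ in absolute value. This proves (1).
\end{proof}

From now on $\eta$ and $R$ are as in Lemma \ref{aux}. We enlarge $\nu_0$ so that $c_1\nu_0\ge2$.

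\begin{lemma}\label{large}
There are $O(\log H)$ integers $0\le\tau\le R$ for which $K_\tau$ is a field containing a nonconstant $S$-exceptional $u$ with $h(u)\ge\nu_0\log H$.
\end{lemma}
\begin{proof}
By (\ref{baker}) we have $h(u)\le H^{O(1)}$. So $O(\log H)$ ranges $[h_0,1.1h_0]$ cover all the heights in question. Apply Lemma \ref{aux} to one range, with $l=1$. Fix a class, with polynomial $f=f_0+f_1Y$. It suffices to show that the class involves $O(1)$ values of $\tau$.

Suppose $g=\sum g_i(x)e_i\ne0$, where the $g_i\in\Q[x]$ have degree $O(\nu)$. The norm of $g$ to $\Q(x)$ is a nonzero polynomial of degree $O(\nu)$. When $K_\tau$ is a field, this norm vanishes at $\tau$ to order $n\ord_\tau g$. Hence there are only $O(1)$ such $\tau$ with $\ord_\tau g\gg\nu$.

Let $\omega=f_0'f_1-f_0f_1'$, the derivatives being taken with respect to $x$ in $\cK$. Since $\theta'=-F_x(x,\theta)/F_Z(x,\theta)$, the element $\Delta\omega$ is a combination of the $e_i$ with polynomial coefficients of degree $O(\nu)$. For $(\tau,u)$ in the class, we have
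$$\omega=f(x,u)'f_1-f(x,u)f_1'\qquad\text{in }K_\tau[[x-\tau]].$$
So $\ord_\tau\omega\ge c_1\nu-1\ge c_1\nu/2$. If $\omega\ne0$, we are done.

If $\omega=0$, then $f=g\cdot(a_0+a_1Y)$, where $g\ne0$ is one of $f_0,f_1$, and $a_0,a_1\in\cK$ are algebraic over $\Q$ and not both zero. The expansion at $\tau$ sends $a_0$ and $a_1$ into $K_\tau$. As $u$ is nonconstant, $a_0+a_1u\ne0$. Hence $\ord_\tau g>c_1\nu$, and we are done again.
\end{proof}

Choose a primitive element $\vartheta$ of $\cK/\Q(x)$ that is a combination of the $e_i$ with bounded integer coefficients. Its minimal polynomial $\Psi_0\in\Z[x,Z]$ is moderate. If $\Psi_0(\tau,Z)$ is irreducible, then $K_\tau$ is a field. By (\ref{hit}), this holds for all but $O(R^{3/5})$ integers $0\le\tau\le R$.

\begin{lemma}\label{curve}
Let $\Phi\in\Z[x,Y]$ be nonzero and moderate. There are $O(R^{3/5})$ integers $0\le\tau\le R$ for which $K_\tau$ is a field containing a nonconstant $S$-exceptional $u$ with $\Phi(\tau,u)=0$.
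\end{lemma}
\begin{proof}
We may assume that $\Phi$ is irreducible and of positive degree in $Y$. By (\ref{hit}), we may also assume that $\Phi(\tau,Y)$ is irreducible of the same degree. It is then a nonzero rational multiple of the minimal polynomial of $u$.

\textbf{Case 1: $\Phi$ has no root in $\cK$.} Let $\vartheta_i$ and $U_b$ be the roots of $\Psi_0$ and $\Phi$ over $\Q(x)$. Choose a bounded integer $a\ne0$ for which the $\vartheta_i+aU_b$ are distinct. They are the roots of the moderate polynomial
$$\Psi(x,Z)=\operatorname{Res}_Y\big(\Phi(x,Y),\Psi_0(x,Z-aY)\big).$$
Each of them generates $\Q(x,\vartheta_i,U_b)$, which has degree greater than $n$ over $\Q(x)$. So every irreducible factor of $\Psi$ that involves $Z$ has degree greater than $n$ in $Z$. But $\Psi(\tau,Z)$ has the root $\vartheta(\tau)+au\in K_\tau$, which has degree at most $n$. By (\ref{hit}), this happens for $O(R^{3/5})$ values of $\tau$.

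\textbf{Case 2: $\Phi$ has a root $U\in\cK$.} If $U$ were algebraic over $\Q$, then $u$ would be constant. So $U$ has both a zero and a pole, and by (A) they cannot both lie above $x=\infty$. Hence one of $U$ and $1/U$ is not integral over $\Q[x]$. Its monic minimal polynomial then has a coefficient $g_1/g_2$, where $g_1,g_2\in\Z[x]$ are moderate and coprime, and $\deg g_2\ge1$.

The value $g_1(\tau)/g_2(\tau)$ is a coefficient of the monic minimal polynomial of $u$ or of $1/u$, so it lies in $\Z_S$. Thus the part of $g_2(\tau)$ prime to $S$ divides the resultant of $g_1$ and $g_2$. Both $g_2(\tau)$ and this nonzero resultant are at most $H^{O(1)}$ in absolute value. The divisor bound leaves $O_\epsilon(H^\epsilon)$ possibilities for $g_2(\tau)$, and therefore for $\tau$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{short}}]
We have already bounded the number of $\tau$ for which $K_\tau$ is not a field. Put $\epsilon_0=\eta/(8n(n+1))$, and sort the nonconstant $S$-exceptional $u\in K_\tau$ by height.

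There are $O(R^{1/8})$ algebraic numbers of degree at most $n$ with $h(u)\le\epsilon_0\log H$. Applying Lemma \ref{curve} to their minimal polynomials gives $O(R^{1/8+3/5})$ values of $\tau$.

The heights between $\epsilon_0\log H$ and $\nu_0\log H$ are covered by $O(1)$ ranges $[h_0,1.1h_0]$. Apply Lemma \ref{aux} with $l=\lceil\nu_0/\epsilon_0\rceil$. This is not circular, because $\eta$ does not depend on $l$. Here $\nu_0\le\nu\ll1$, so the norm $\Phi\in\Z[x,Y]$ of each auxiliary polynomial $f$ is nonzero and moderate. It satisfies $\Phi(\tau,u)=0$ on the class of $f$. Lemma \ref{curve} gives $O(R^{3/5})$ values of $\tau$.

The remaining heights are covered by Lemma \ref{large}. Since $1/8+3/5<3/4$, the theorem follows.
\end{proof}

\subsection{Uniformity in a box}
Let $k$ and $m$ be as in Theorem \ref{unit}. Put $e=[k:\Q]$, and identify $O_k$ with $\Z^e$. Define
$$g_t(Z)=\begin{cases}Z^2-t,& t\in O_k,\ \text{if }m=2,\\ Z^3+t_1Z^2+t_0t_2Z+t_0^2t_3,& t=(t_0,\dots,t_3)\in O_k^4,\ \text{if }m=3.\end{cases}$$
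Thus $t$ runs over $\Z^r$, where $r=e$ if $m=2$ and $r=4e$ if $m=3$.

Let $T$ be a vector of $r$ indeterminates. When $e=2$, the $O_k$-coordinates of $T$ and their conjugates are independent linear forms. So in all cases $\prod_{\sigma\in\Gal(k/\Q)}g_T^\sigma$ has Galois group $S_m^e$, over $\bar k(T)$ as well as over $k(T)$. Choose an integer linear combination of its roots that generates its splitting field. Let $P\in O_k[T][Z]$ be the minimal polynomial of this element.

The polynomial $P$ is absolutely irreducible. It is homogeneous if the coordinates of $T$ have weight $1$ and $Z$ has weight $(m-1)/2$. If $P(t,Z)$ is irreducible over a number field $M\supseteq k$, then by comparing degrees,
$$M_t:=M[Z]/(P(t,Z))$$
is the splitting field of $\prod_\sigma g_t^\sigma$ over $M$.

\begin{theorem}\label{box}
Fix $\mathbf v\in\Z^r$. Let $M\supseteq k$ have degree at most $6$ and $\Disc(M)\le H^{4r}$, and suppose that $P(\mathbf v,Z)$ is irreducible over $M$. Then for all but $O(H^{r-\delta_1})$ vectors $t\in\Z^r$ with $\|t\|\le H$, the algebra $M_t$ is a field, and each of its $S$-exceptional elements is conjugate to an element of $M_{\mathbf v}$. Here $\delta_1>0$ and the implied constant do not depend on $M$.
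\end{theorem}
\begin{proof}
Let $\mu=1/(2|S|)$. For each prime $p\in S$, take the least power of $p$ exceeding $H^\mu$, and let $q\ll H^{1/2}$ be the product of these powers. The polynomial $D=\Nm_{k/\Q}\disc_ZP\in\Z[T]$ is homogeneous, and $D(\mathbf v)\ne0$. Call $t\in\Z^r$ with $\|t\|\le2H$ \emph{good} if
$$D(t+z\mathbf v)\ne0\ \text{ for all complex }|z|\le H^{3/4},\qquad |D(t)|_p\ge H^{-\mu/4}\ \text{ for all primes }p\in S.$$

The box $\|t\|\le2H$ is covered by $O(H^{r-1})$ progressions with difference $\mathbf v$ and length $O(H)$. On each of them, $D$ is a polynomial in one variable with leading coefficient $D(\mathbf v)$. A point that is not good lies within $H^{3/4}$ of a complex root of this polynomial, or $p$-adically within $O(H^{-\mu/(4\deg D)})$ of a root. So all but $O(H^{r-\delta_2})$ points are good, for some $\delta_2>0$.

For good $t$, we check the assumptions of Theorem \ref{short} for $F(x,Z)=P(t+qx\mathbf v,Z)$, with $\gamma=\mu/3$. Write $z=qx$.

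By homogeneity, rescaling $Z$ by $z^{(m-1)/2}$ turns $F$ into $P(\mathbf v+t/z,Z)$, which reduces to $P(\mathbf v,Z)$ at $z=\infty$. So $F$ is irreducible even over $M((z^{-1/2}))$, and (A) holds. By Hensel's lemma, $\cK$ embeds in $M_{\mathbf v}((z^{-1/2}))$. Hence every constant is conjugate to an element of $M_{\mathbf v}$.

On the complex disc $|z|\le H^{3/4}/2$, the roots of $F$ are holomorphic and bounded by $H^{O(1)}$, and $|D(t+z\mathbf v)|\ge2^{-\deg D}$. In the variable $x$ this disc has radius $\gg H^{1/4}$. So Cauchy's inequality gives (B) at $\infty$. At a prime $p\in S$, both $\theta$ and $D(t)/D(t+z\mathbf v)$ are power series in $z/D(t)^2$ with integral coefficients. For $\theta$, this is (\ref{eis}) applied in the variable $z$. Since $|q/D(t)^2|_p\le H^{-\mu/2}$, we get (B) at $p$.

Let $\mathcal E$ be the set of vectors with $\|t\|\le H$ for which the conclusion fails. For each $0\le\tau\le R$, every element of $\mathcal E$ can be written as $t+q\tau\mathbf v$ with $\|t\|\le2H$. Counting the pairs $(t,\tau)$ by Theorem \ref{short} gives
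$$R\,|\mathcal E|\ll H^rR^{3/4}+H^{r-\delta_2}R.$$
So we may take $\delta_1=\min(\eta/4,\delta_2)$.
\end{proof}

\subsection{Uniformity for fields ordered by discriminant}
We first put almost all fields into a box of nearly optimal size. For $m=3$, this is the usual reduction theory of binary cubic forms.

\begin{lemma}\label{red}
Let $\Sigma\ge1$. All but $O(X/\Sigma^2)$ extensions $L/k$ of degree $m$ with $\Disc(L)\le X$ are of the form $k[Z]/(g_t)$ with $\|t\|\ll X^{1/r}\Sigma^3$.
\end{lemma}
\begin{proof}
Give the lattice $O_L/O_k$ the norm $\max|\xi^{(i)}-\xi^{(i')}|$, the maximum being over pairs of embeddings of $L$ that agree on $k$. Its covolume is $\asymp\Disc(L)^{1/2}$. Let $\alpha$ be a shortest nonzero vector, of length $\lambda_1$.

If $m=2$, then $\lambda_1\ll X^{1/(2e)}$ by Minkowski's theorem. We take $t=(\alpha^{(1)}-\alpha^{(2)})^2$.

Let $m=3$, and let $\beta$ be a shortest vector outside $k\alpha$, of length $\lambda_2$. The successive minima are $\asymp\lambda_1$ and $\asymp\lambda_2$, each $e$ times. So $(\lambda_1\lambda_2)^e\asymp\Disc(L)^{1/2}$.

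Let $d$ be the determinant of the conjugates of $1,\alpha,\beta$ over $k$. At each infinite place $|d|\ll\lambda_1\lambda_2$, while
$$|\Nm_{k/\Q}d^2|\asymp[O_L:O_k+O_k\alpha+O_k\beta]^2\Disc(L).$$
Hence this index is bounded, and $|d|\asymp\lambda_1\lambda_2$ at each infinite place. Consider the index form
$$\phi(x,y)=d^{-1}\prod_{i<i'}\big((\alpha^{(i)}-\alpha^{(i')})x+(\beta^{(i)}-\beta^{(i')})y\big)\in k[x,y].$$
Its coefficients are integer combinations of the structure constants of the basis $1,\alpha,\beta$. So after multiplication by a fixed integer, it becomes $\sum t_ix^{3-i}y^i$ with $t_i\in O_k$ and $t_0\ne0$. Its roots are distinct and are permuted like the embeddings of $L$ over $k$. Hence $L\simeq k[Z]/(g_t)$. With $s=(\lambda_2/\lambda_1)^{1/2}$, we have
\begin{equation}\label{skew}
|t_i|\ll X^{1/r}s^{2i-3}\qquad\text{at each infinite place.}
\end{equation}
This proves the claim for the fields with $s\le\Sigma$.

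Now consider the fields with $s_0\le s\le2s_0$. Since $t_0\ne0$, all the bounds in (\ref{skew}) are $\gg1$, so $O(X)$ forms satisfy them. Each field gives $\gg s_0^2$ distinct forms with such bounds, namely $\phi(x+ay,y)$ for the integers $|a|\le s_0^2$. So there are $O(X/s_0^2)$ of these fields. Summing over dyadic $s_0\ge\Sigma$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{unit}}]
Since $P$ is absolutely irreducible, Hilbert's irreducibility theorem gives fixed vectors $\mathbf v_1,\dots,\mathbf v_6\in\Z^r$ for which the algebras $N_i=k[Z]/(P(\mathbf v_i,Z))$ are linearly disjoint fields over $k$. They are Galois over $\Q$.

As $[M:k]<8$, one of $N_1N_2$, $N_3N_4$, $N_5N_6$ meets $M$ only in $k$. Suppose it is $N_1N_2$. Then $P(\mathbf v_1,Z)$ and $P(\mathbf v_2,Z)$ are irreducible over $M$. The fields $MN_1$ and $MN_2$ are Galois over $\Q$, and their intersection is $M$.

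Apply Lemma \ref{red} with $\Sigma=X^\epsilon$. Apply Theorem \ref{box} to $\mathbf v_1$ and to $\mathbf v_2$, with $H$ a large constant multiple of $X^{1/r+3\epsilon}$. Apart from
$$O\big(X^{1-2\epsilon}+X^{(1/r+3\epsilon)(r-\delta_1)}\big)$$
extensions $L$, we have $M\tilde L\simeq M_t$, and each $S$-exceptional element of this field lies in $MN_1\cap MN_2=M$. Since $\delta_1$ does not depend on $\epsilon$, we finish by taking $\epsilon$ small.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[\textbf{Proof of Theorem \ref{irr}}]
We may assume that $2\in S$. Let $\Disc(K)\le X$, and let $E/K$ have good reduction outside $S$ and $j(E)\notin\Q$. Put $d=\Disc^S(K)$. Each value of $d$ comes from $O(1)$ fields $K$, so we count the values of $d$, and we may assume $d>1$. Take $k$, $B$ and $\lambda$ from Theorem \ref{twin}. Then
$$K=\Q(j(E))\subseteq\Q(\lambda).$$
Recall that in bounded degree the $S$-part of a discriminant is bounded.

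\textbf{Case 1: $k$ is a field.} There are finitely many possible $k$. Since $d>1$, the algebra $B$ is $L$ or $k\times L$, for a field $L$ of degree $3$ or $2$ over $k$. We have $\Disc^S(L)=d$ and $\lambda\in\tilde L$. Also $\lambda\notin k$, because $K\ne k$. Theorem \ref{unit} with $M=k$ leaves $O(X^{1-\delta})$ values of $d$.

\textbf{Case 2: $k=\Q\times\Q$.} Now $B=B_1\times B_2$ is a product of cubic \'etale algebras over $\Q$. Put $d_i=\Disc^S(B_i)$, and order the factors so that $d_1\le d_2$. Then $d=d_1d_2$ is squarefree, $d_1\le X^{1/2}$ and $d_2>1$. So $B_2$ is $L$ or $\Q\times L$, for a field $L$ with $\Disc(L)\ll X/d_1$.

Let $M=\tilde B_1$. Then $\lambda\in\tilde B=M\tilde L$. The primes dividing $d_2$ ramify in $K$ but not in $M$, so $\lambda\notin M$. Moreover $\Disc(M)\ll d_1^3\le(X/d_1)^3$. By Theorem \ref{unit}, each $B_1$ allows $O((X/d_1)^{1-\delta})$ fields $L$.

There are $O(Y)$ algebras $B_1$ with $d_1\le Y$, by \cite{DH} or by Lemma \ref{red}. So the number of values of $d$ is
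$$\ll\sum_{B_1:\ d_1\le X^{1/2}}(X/d_1)^{1-\delta}\ll X^{1-\delta/2}.\qedhere$$
\end{proof}

For Theorem \ref{main} we also need a tail estimate for the rational $j$-invariants. We use the inequality
\begin{equation}\label{ht}
\sum_{n\le y}g(n)\ll\frac{y}{\log y}\sum_{n\le y}\frac{g(n)}{n},
\end{equation}
which holds uniformly for multiplicative $g$ with $0\le g\le1$ and $y\ge2$ \cite[Theorem 01]{HT}.

\begin{lemma}\label{tailj}
There is $\delta>0$ such that, for $X,Y\ge2$, the number of quadratic fields with $\Disc(K)\le X$ that lie in some $\cF_j$ with $c(j)>Y$ is
$$O\Big(Y^{-\delta}\frac{X}{\sqrt{\log X}}+X^{1-\delta}\Big).$$
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the set of values $c(j)$ for admissible $j$. By Lemma \ref{cj} and Theorem \ref{unit} with $k=M=\Q$, there is $\delta_0>0$ with
\begin{equation}\label{sparse}
\sharp\{c\in\mathcal C: c\le y\}\ll y^{1-\delta_0}.
\end{equation}

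Fix $c\in\mathcal C$ and one of the at most three characters $\psi$ that go with it. By Lemma \ref{setzer}, the product of the ramified primes of a corresponding field $K$ is $cn$. Here $n\le X/c$ is squarefree, and $\psi(q)=1$ for all primes $q\mid n$. Each $n$ comes from $O(1)$ fields.

Suppose $c\le X^{1/2}$. Let $g$ be the indicator function of the squarefree integers whose prime factors all satisfy $\psi(q)=1$, and let $\sigma=1+1/\log X$. Then
$$\Big(\sum_{n\le X}\frac{g(n)}n\Big)^2\ll\prod_{\psi(q)=1}(1+q^{-\sigma})^2\le\zeta(\sigma)L(\sigma,\psi)\ll\log X\,\log c.$$
By (\ref{ht}), the pair $(c,\psi)$ contributes $O\big(c^{-1}\sqrt{\log c}\cdot X/\sqrt{\log X}\big)$ fields. For $c>X^{1/2}$, we use the trivial bound $O(X/c)$. Summing over $c>Y$ by means of (\ref{sparse}) proves the lemma with $\delta=\delta_0/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We pass from truncated counts to the full count by a uniform tail bound, a standard device in the counting of number fields; see e.g.\ \cite{DH,Wang}. Fix the sign. For $Y\ge2$, let $N_Y(X)$ be the number of quadratic fields of that sign with $\Disc(K)\le X$ that lie in some $\cF_j$ with $c(j)\le Y$. Only finitely many $j$ are involved.

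\medskip
\textbf{1. Estimate $N_Y(X)$.}

Fix the completions of $K$ at all primes $p\le Y$. Then $\Disc(K)$ is a fixed multiple of a squarefree integer $n$ with no prime factor up to $Y$. The fields with these completions correspond to the $n$ in certain residue classes modulo $4\prod_{p\le Y}p$.

By Lemma \ref{setzer}, there is a finite set of nontrivial primitive quadratic characters, depending on the completions, with the following property. The field $K$ is counted by $N_Y(X)$ exactly when some $\psi$ in the set has $\psi(q)=1$ for all primes $q\mid n$.

Two distinct characters of the set both equal $1$ on a set of primes of density $1/4$. So by (\ref{ht}), only $O_Y(X/(\log X)^{3/4})$ integers $n$ qualify for more than one $\psi$.

For a single $\psi$, we detect the residue classes by Dirichlet characters $\chi$. The series
$$\prod_{q>Y,\ \psi(q)=1}(1+\chi(q)q^{-s})$$
is $(L(s,\chi)L(s,\chi\psi))^{1/2}$ times an Euler product that converges absolutely for $\Re s>1/2$. It has a singularity of type $(s-1)^{-1/2}$ if $\chi$ or $\chi\psi$ is principal, and is regular on $\Re s=1$ otherwise. We apply the Selberg--Delange method \cite[Chapter II.5]{Ten}, and sum over the finitely many choices of completions, $\psi$ and $\chi$. This gives a constant $C_Y\ge0$ with
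$$N_Y(X)=(C_Y+o(1))\frac{X}{\sqrt{\log X}}.$$

\medskip
\textbf{2. Bound $N^\pm(X)-N_Y(X)$.}

Consider a field counted by $N^\pm(X)$ but not by $N_Y(X)$. Either it carries a curve with everywhere good reduction and $j\notin\Q$, or it lies in some $\cF_j$ with $c(j)>Y$. By Theorem \ref{irr} and Lemma \ref{tailj},
$$0\le N^\pm(X)-N_Y(X)\ll Y^{-\delta}\frac{X}{\sqrt{\log X}}+X^{1-\delta},$$
with constants independent of $Y$.

\medskip
\textbf{3. Let $Y$ tend to infinity.}

The first two steps give
$$C_Y\le\liminf_{X\to\infty}\frac{N^\pm(X)}{X/\sqrt{\log X}}\le\limsup_{X\to\infty}\frac{N^\pm(X)}{X/\sqrt{\log X}}\le C_Y+O(Y^{-\delta}).$$
So the nondecreasing function $C_Y$ is bounded. Its limit $C^\pm$ satisfies
$$N^\pm(X)=(C^\pm+o(1))\frac{X}{\sqrt{\log X}},$$
and $C^\pm>0$ by (\ref{lower}). The count restricted to rational $j$-invariants lies between $N_Y(X)$ and $N^\pm(X)$ for every $Y$. It therefore satisfies the same formula.
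\end{proof}

\end{document}
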